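# Dynamic scaling and uniqueness of self-similar profiles in Smoluchowski's coagulation equation with sum and product kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scaling hypothesis for Smoluchowski's equation predicts that solutions approach a universal self-similar profile. Earlier proofs concern the solvable kernels and small perturbations of the constant kernel. We first prove the hypothesis for the non-solvable kernels $x^\lambda+y^\lambda$, $0<|\lambda|\le 3/5$, and solutions of finite mass, with an algebraic rate under a moment condition. For $|\lambda|\le1/2$ we also prove uniqueness and attraction for the profiles with algebraic tails. We then show that the product kernel $2(xy)^\alpha$ has exactly one profile of given mass in the whole range $0<\alpha<1/2$. The proofs adapt a uniqueness argument for nonlocal wavefronts due to E. Trofimchuk, Pinto and S. Trofimchuk.

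## 1. Introduction

This paper concerns Smoluchowski's coagulation equation
$$
\partial_t f(t,x)=\frac12\int_0^x K(y,x-y)f(t,y)f(t,x-y)\,dy-f(t,x)\int_0^\infty K(x,y)f(t,y)\,dy \tag{1}
$$
with the sum kernel or the product kernel,
$$
K(x,y)=x^\lambda+y^\lambda,\quad 0<|\lambda|<1,\qquad\text{or}\qquad K(x,y)=2(xy)^\alpha,\quad 0<\alpha<\tfrac12. \tag{2}
$$
The size distribution $f_t=f(t,\cdot)$ may be a non-negative measure on $(0,\infty)$. For a measure $f$ and $q>0$, put
$$
e_q(x)=1-e^{-qx},\qquad M_p[f]=\int x^p f(dx),\qquad B_p[f](q)=\int e_q(x)\,x^p f(dx),\qquad B=B_0 .
$$
The function $B[f]$ determines $f$, since its derivative is the Laplace transform of $xf$. We have $e_q(x)+e_q(y)-e_q(x+y)=e_q(x)e_q(y)$. Hence testing (1) with $e_q$ gives $\partial_tB=-B_\alpha^2$ for the product kernel, and for the sum kernel it gives
$$
\partial_tB=-B\,B_\lambda. \tag{3}
$$

Write $\lambda_+=\max(\lambda,0)$. For the sum kernel, a *solution* on $I=[0,\infty)$ or $I=(0,\infty)$ is a measurable family of non-zero measures $f_t$ such that $M_\lambda[f_t]+M_{\lambda_+}[f_t]$ is locally bounded on $I$ and (3) holds in time-integrated form for every $q>0$. If $\lambda>0$, every non-zero $f_0$ with $M_\lambda[f_0]<\infty$ generates a solution [9]. If $\lambda<0$, existence is elementary for finite measures supported in $[1,\infty)$, where the kernel is bounded. No other existence theorem for (1) will be needed.

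The *scaling hypothesis* [5, 11] asserts that for a homogeneous kernel of degree less than one, solutions of finite mass approach, after rescaling, a self-similar profile which depends only on the mass. It is a central open problem for (1). The following statement collects the closest earlier results.

**Proposition 1.**

*(a) For $K=2$, $x+y$ and $xy$, the self-similar solutions and their domains of attraction are known [16].*

*(b) For the product kernel, and for the sum kernel with $0<\lambda<1$, there is a self-similar profile of unit mass [7] (see also [6]). There are also profiles with algebraic tails [18].*

*(c) For the sum kernel with $0<\lambda<1$, two profiles with the same mass and the same moment $M_\lambda$ coincide [3]. The profile of given mass is unique for $K=2(xy)^{-\alpha}$, $\alpha>0$ [13], and for certain kernels of degree zero sufficiently close to a constant [17].*

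*(d) For sufficiently small bounded perturbations of the constant kernel, homogeneous of degree zero, solutions from a suitable class converge to the profile [4, 20].*

Three comments will place our results. First, the convergence theorems that we know outside the solvable cases are all perturbative. Second, the moment $M_\lambda$ in (c) is not prescribed by the problem, so [3] leaves uniqueness open for the sum kernel. The theorem of [13] concerns negative exponents only, and for small positive exponents the profiles are predicted to oscillate strongly near zero [15]. Third, homogeneity alone does not force convergence, as the diagonal kernel shows [14]. A proof must therefore use the structure of $K$.

For the sum kernel, let $\lambda_+<\sigma\le1$. A self-similar solution of order $\sigma$ has the form
$$
B(t,q)=S^{-\sigma}\Phi(Sq),\qquad S=t^{1/(\sigma-\lambda)},\qquad \Phi=B[F].
$$
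With $\Phi_p=B_p[F]$, equation (3) becomes
$$
\sigma\Phi-q\Phi'=(\sigma-\lambda)\,\Phi\,\Phi_\lambda. \tag{4}
$$
A non-negative measure $F$ satisfying (4) is a *profile of order $\sigma$*. It is *normalised* if $\Phi(q)\sim q^\sigma$ as $q\to0$. For $\sigma=1$ this means $M_1[F]=1$. For $\sigma<1$ it means $F([x,\infty))\sim x^{-\sigma}/\Gamma(1-\sigma)$ as $x\to\infty$. Here is our first main result.

**Theorem 2.** *Let $K=x^\lambda+y^\lambda$, and assume one of the following:*

*(i) $0<|\lambda|\le 1/2$ and $\lambda_+<\sigma\le1$;*

*(ii) $0<|\lambda|\le3/5$ and $\sigma=1$.*

*Then there is exactly one normalised profile $F_\sigma$ of order $\sigma$.*

*Let $(f_t)_{t\ge0}$ be a solution such that $b=B[f_0]$ is regularly varying at $0$ with index $\sigma$. If $t,s\to\infty$ with $t\,s^\lambda b(1/s)\to1$, then*
$$
\frac1{b(1/s)}\int\varphi(x/s)\,f_t(dx)\longrightarrow\int\varphi\,dF_\sigma \tag{5}
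$$
*for every continuous $\varphi$ with $|\varphi(x)|\le C\min(x,1)$.*

The case of finite mass is the scaling hypothesis.

**Corollary 3.** *Let $0<|\lambda|\le3/5$, and let $(f_t)_{t\ge0}$ be a solution with $M_1[f_0]=1$. Put $S=(1+t)^{1/(1-\lambda)}$. Then, for every bounded continuous $\varphi$,*
$$
\int\varphi(x/S)\,x f_t(dx)\longrightarrow\int\varphi(x)\,xF_1(dx),\qquad t\to\infty .
$$
*If also $M_{3/2}[f_0]<\infty$, there is $\gamma>1$ such that*
$$
\int_0^\infty\bigl|S\,B[f_t](q/S)-B[F_1](q)\bigr|^2\,\frac{dq}{q^{\gamma+2}}\le C\,S^{1-\gamma}. \tag{6}
$$
*When $|\lambda|\le1/2$, every $\gamma\in(1,2-|\lambda|)$ is allowed.*

**Example 4.** Take $K=\sqrt x+\sqrt y$ and $f_0=\delta_1$. The mass distribution converges on the size scale $t^2$, and the integral in (6) can be made $O(t^{-1+\varepsilon})$ for any $\varepsilon>0$.

For $0<\lambda<1$, the profiles studied in [8] behave like $x^{-\tau}$ near zero, where $\tau=2-(1-\lambda)M_\lambda[F]$. Dimensional analysis does not determine this exponent. Theorem 2 shows that it has only one possible value when $\lambda\le3/5$.

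**Example 5.** Take $K=x^{-1/2}+y^{-1/2}$, and suppose that $f_0([x,\infty))\sim x^{-\sigma}/\Gamma(1-\sigma)$ with $0<\sigma<1$. Then $b(q)\sim q^\sigma$, and (5) holds with $s=t^{1/(\sigma+1/2)}$. Thus the tail of the initial datum selects the limit, as it does for the constant kernel.

For the product kernel, a self-similar solution of finite mass is $B(t,q)=S^{-1}\Phi(Sq)$ with $S=t^{1/(1-2\alpha)}$. Its profile satisfies
$$
\Phi-q\Phi'=(1-2\alpha)\,\Phi_\alpha^2. \tag{7}
$$
Our second main result settles uniqueness for this family.

**Theorem 6.** *For every $\alpha\in(0,1/2)$, exactly one non-negative measure $F$ with $M_1[F]=1$ satisfies (7).*

Both theorems come from the uniqueness proof for wavefronts in [21], which builds on [19]. There, two fronts of a nonlocal logistic equation are translated until their leading terms at the zero state agree. Their difference is multiplied by a suitable exponential weight. The local and nonlocal parts of the resulting equation then have incompatible signs.

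In the variable $\ln q$, equation (4) is also a nonlocal logistic equation. Dilations become translations, and powers of $q$ become exponential weights. However, the pointwise sign in [21] comes from sliding and from an order-preserving operator, and neither is available here. We replace it by the sign of an integral, which the Mellin transform reduces to a property of $\Gamma(\lambda-z)/\Gamma(-z)$. In this form the argument also applies to time-dependent solutions, and it yields a Lyapunov functional for (3).

Some other ingredients are classical. The transform $B$ is the one used in [16], and weighted norms of such transforms give contractions for the solvable kernels [2]. The function $H$ below is Volterra's Lyapunov function. The frequency condition resembles the stability criteria for systems with time-varying gains [10]. Deducing convergence from uniqueness for singular data follows the rescaling method of [12].

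We do not settle the sum kernels with $|\lambda|>3/5$, nor the attraction of the profile in Theorem 6. Remark 8 explains the first restriction.

Section 2 proves Theorem 2 and Corollary 3. Section 3 proves Theorem 6.

## 2. Sum kernels: the scaling limit

### 2.1. Auxiliary estimates

For $\xi>0$ and an interval $J\subset[0,\infty)$, set
$$
\omega_\xi(J)=\int_J\frac{\xi\,dr}{r^2+\xi^2}.
$$
Then $\omega_\xi([0,\infty))=\pi/2$ and $\omega_\xi([a,c])=\arg(a+i\xi)-\arg(c+i\xi)$. For $0<\beta<1$ and $j\in\{1,2\}$, define
$$
n_j(z)=\frac{z}{z-\beta}\,\frac{\Gamma(j+\beta-z)}{\Gamma(j-z)},\qquad \beta<\operatorname{Re}z<j .
$$
This function has no zeros or poles in the strip. It is positive on the real axis, and $n_j(\bar z)=\overline{n_j(z)}$. Note that $n_1(z)=\Gamma(\beta-z)/\Gamma(-z)$.

Gauss's product formula gives
$$
\frac{\Gamma(w+\beta)}{\Gamma(w)}=\lim_{N\to\infty}N^\beta\prod_{k=0}^N\frac{w+k}{w+\beta+k}.
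$$
Hence, for $z=\rho+i\xi$ with $\xi>0$, the branch of the argument that vanishes on the real axis satisfies
$$
-\arg n_j(z)=\omega_\xi([\rho-\beta,\rho])+\sum_{k\ge0}\omega_\xi\bigl([j-\rho+k,\ j-\rho+k+\beta]\bigr). \tag{8}
$$

**Lemma 7.** *If $\beta\le1/2$, then $\operatorname{Re}n_1\ge0$ in the strip $\beta<\operatorname{Re}z<1$. If $\beta\le3/5$, then $\operatorname{Re}n_1\ge0$ in some vertical strip around the line $\operatorname{Re}z=(1+\beta)/2$.*

*Proof.* By (8), the harmonic function $\arg n_1$ is bounded by $\pi$ in the strip. It extends continuously to the boundary, except at the points $\beta$ and $1$.

For $\rho=\beta$, the intervals in (8) are $[0,\beta]$ and $[k+1-\beta,k+1]$, $k\ge0$. For $\rho=1$, they are $[1-\beta,1]$ and $[k,k+\beta]$, $k\ge0$. If $\beta\le1/2$, the intervals have disjoint interiors in both cases. So $|\arg n_1|\le\pi/2$ on the boundary. The maximum principle for bounded harmonic functions, which allows finitely many exceptional boundary points, gives the first assertion.

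Now let $z=(1+\beta)/2+i\xi$ and $a=(1-\beta)/2$. The reflection formula gives
$$
n_1(z)=\frac{|\Gamma(1-a+i\xi)|^2}{\pi(a^2+\xi^2)}\,(1-a+i\xi)(a-i\xi)\sin\pi(a-i\xi).
$$
Therefore $\operatorname{Re}n_1(z)$ has the sign of
$$
\Bigl(\frac{1-\beta^2}{4}+\xi^2\Bigr)\cot\frac{\pi\beta}{2}-\beta\,\xi\tanh\pi\xi. \tag{9}
$$
This expression is even in $\xi$, positive at $\xi=0$, and decreasing in $\beta$. So it suffices to take $\beta=0.6$ and $\xi>0$. The first term then exceeds $0.725\,(0.16+\xi^2)$.

- If $\xi\le0.6$, the first term exceeds $0.58\,\xi$. The second is less than $0.576\,\xi$, because $\tanh(0.6\pi)<0.96$.
- If $\xi\ge0.6$, then $0.16+\xi^2>0.86\,\xi$. So the first term exceeds $0.62\,\xi$, and the second is less than $0.6\,\xi$.

Thus $\operatorname{Re}n_1>0$ on the line. By Stirling's formula, $|\arg n_1|\to\pi\beta/2$ as $|\xi|\to\infty$, uniformly in $\rho$. Hence positivity persists on all nearby lines. ∎

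**Remark 8.** Expression (9) is negative for $\beta=2/3$ and $\xi=1/2$. So the second assertion of Lemma 7 fails at $\beta=2/3$. This does not indicate that the scaling hypothesis fails there.

Take $\beta=|\lambda|$. We call $\gamma\in(|\lambda|,2-|\lambda|)$ *admissible* if $\operatorname{Re}n_1\ge0$ on the line $\operatorname{Re}z=(\gamma+|\lambda|)/2$. By Lemma 7, every $\gamma$ in this interval is admissible when $|\lambda|\le1/2$. Every $\gamma$ close to $1$ is admissible when $|\lambda|\le3/5$.

For $u,v>0$, put $H(u,v)=u\ln(u/v)-u+v$. This function is homogeneous of degree one. The inequalities $2(1-r^{-1/2})\le\ln r\le r-1$ give
$$
(\sqrt u-\sqrt v)^2\le H(u,v)\le (u-v)^2/v. \tag{10}
$$
Since $B_\lambda\le M_\lambda$ is locally bounded in time, every solution satisfies
$$
B(t,q)=B(t_0,q)\exp\Bigl(-\int_{t_0}^tB_\lambda(r,q)\,dr\Bigr)>0. \tag{11}
$$
The next lemma is the main step.

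**Lemma 9.** *Let $\gamma$ be admissible and $p=(\gamma+\lambda)/2$. Let $f_t$, $g_t$ be solutions on the same interval, with $M_p[f_t]+M_p[g_t]$ locally bounded. Then*
$$
X(t)=\int_0^\infty H\bigl(B[f_t](q),B[g_t](q)\bigr)\,\frac{dq}{q^{\gamma+1}}\in[0,\infty]
$$
*is non-increasing.*

*Proof.* Write $U=B[f_t]$, $V=B[g_t]$ and $D=U-V$. Use the subscript $\lambda$ for the corresponding transforms $B_\lambda$. Since $U\ln(U/V)=H+D$, equation (3) gives, for each $q$ and almost every $t$,
$$
\partial_tH(U,V)=-UU_\lambda\ln\frac UV+DV_\lambda=-U_\lambda H(U,V)-DD_\lambda\le-DD_\lambda. \tag{12}
$$

We show that the weighted integral of $DD_\lambda$ is non-negative. Let $h=f_t-g_t$ and $\mathcal M(z)=\int x^zh(dx)$. Both $p$ and $p-\lambda$ lie in $(0,1)$. For $0<r<1$, the norms of $q\mapsto q^{-r}e_q(x)$ in $L^1(dq/q)$ and $L^2(dq/q)$ are constant multiples of $x^r$. By Minkowski's inequality, $q^{-p}D$ and $q^{\lambda-p}D_\lambda$ belong to both spaces, with norms at most $C\int x^p|h|(dx)$.

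Next,
$$
\int_0^\infty q^{-z}e_q(x)\,\frac{dq}q=-\Gamma(-z)\,x^z,\qquad 0<\operatorname{Re}z<1 .
$$
So for $z=p+i\xi$,
$$
\int_0^\infty q^{-z}D\,\frac{dq}q=-\Gamma(-z)\mathcal M(z),\qquad
\int_0^\infty q^{\lambda-z}D_\lambda\,\frac{dq}q=-\Gamma(\lambda-z)\mathcal M(z).
$$
Since $2p-\lambda=\gamma$, Plancherel's theorem yields
$$
\int_0^\infty DD_\lambda\,\frac{dq}{q^{\gamma+1}}
=\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}\frac{\Gamma(\lambda-z)}{\Gamma(-z)}\;\bigl|\Gamma(-z)\mathcal M(z)\bigr|^2\,d\xi. \tag{13}
$$
If $\lambda>0$, the quotient equals $n_1(z)$. If $\lambda<0$, it equals $1/n_1(z-\lambda)$. In both cases $n_1$ is evaluated on the line with real part $(\gamma+|\lambda|)/2$. Hence (13) is non-negative.

Integrate (12) first in time and then against $q^{-\gamma-1}dq$. The $L^2$ bounds above justify Fubini's theorem for the term $DD_\lambda$, and the lemma follows. ∎

**Lemma 10.** *(a) For every solution, $M_\lambda[f_t]$ is non-increasing, and $M_\lambda[f_t]\le 2/((1-\lambda_+)t)$.*

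*(b) Suppose that a non-negative measure $f$ satisfies $B[f](q)\le A(q^\nu+q^{\nu'})$ for all $q>0$. If $p<\min(\nu,\nu')$, then*
$$
\int_{[R,\infty)}x^pf(dx)\le C A\,(R^{p-\nu}+R^{p-\nu'}),\qquad R>0,
$$
*where $C$ depends only on $p,\nu,\nu'$.*

*Proof.* (a) We have $BB_\lambda=\frac12\iint K\,e_q(x)e_q(y)\,f_t(dx)f_t(dy)$. If $\lambda>0$, integrate (3) against $q^{-1-\lambda}dq$ and use $x^\lambda=c\int_0^\infty e_q(x)q^{-1-\lambda}dq$.

If $\lambda<0$, letting $q\to\infty$ in (3) gives $\partial_tM_0=-M_0M_\lambda$. Hence
$$
\partial_t\int e^{-qx}f_t(dx)=-\frac12\iint K\,\bigl(e^{-qx}+e^{-qy}-e^{-q(x+y)}\bigr)f_t(dx)f_t(dy).
$$
Integrate this against $q^{-1-\lambda}dq$ and use $x^\lambda=c\int_0^\infty e^{-qx}q^{-1-\lambda}dq$.

In both cases the integrands have a fixed sign. Tonelli's theorem shows that $M_\lambda$ is locally absolutely continuous, with
$$
\partial_tM_\lambda=-\frac12\iint (x^\lambda+y^\lambda)\bigl(x^\lambda+y^\lambda-(x+y)^\lambda\bigr)f_t(dx)f_t(dy).
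$$
For $x\le y$, the first factor is at least $y^\lambda$ and the second is at least $(1-\lambda_+)x^\lambda$. Thus $\partial_tM_\lambda\le-\frac12(1-\lambda_+)M_\lambda^2$, which proves (a).

(b) Use $f([R,\infty))\le2B[f](1/R)$ and sum over the intervals $[2^kR,2^{k+1}R)$. ∎

We shall combine Lemma 10 with the elementary bound
$$
B_\lambda[f](q)\le qR\,M_\lambda[f]+\int_{[R,\infty)}x^\lambda f(dx),\qquad R>0. \tag{14}
$$

### 2.2. Uniqueness for singular initial data

From now on, assume (i) or (ii) of Theorem 2. Put
$$
\theta=\sigma-\lambda>0,\qquad \kappa=\frac{\theta}{1+\theta}.
$$

**Lemma 11.** *There is at most one solution on $(0,\infty)$ such that $B(t,q)\to q^\sigma$ as $t\to0$, for every $q>0$. With $S=t^{1/\theta}$, any such solution satisfies*
$$
q^\sigma e^{-C(Sq)^\kappa}\le B(t,q)\le q^\sigma. \tag{15}
$$

*Proof.* The upper bound follows from (11). Lemma 10 and (14) then give $B_\lambda(t,q)\le C(qR/t+R^{-\theta})$. With $R=(t/q)^{1/(1+\theta)}$, we obtain $B_\lambda\le C(q/t)^\kappa$. Hence
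$$
\int_0^tB_\lambda(r,q)\,dr\le Cq^\kappa t^{1-\kappa}=C(Sq)^\kappa,
$$
which proves (15). Lemma 10 also shows that $M_p[f_t]$ is locally bounded on $(0,\infty)$ whenever $\lambda\le p<\sigma$.

Let $\gamma_0=\max(\sigma,|\lambda|)$. Then $(\gamma_0+\lambda)/2<\sigma$. We also have $\gamma_0<\sigma+2\kappa$. This is clear if $\gamma_0=\sigma$. Otherwise $\lambda<0$, so $\theta>|\lambda|$ and $2\kappa>2|\lambda|/(1+|\lambda|)>|\lambda|$. By Lemma 7, we can therefore choose an admissible $\gamma$, slightly larger than $\gamma_0$, such that
$$
\sigma<\gamma<\sigma+2\kappa,\qquad \lambda<p=\frac{\gamma+\lambda}2<\sigma .
$$

Let $U$ and $V$ be the transforms of two solutions as in the statement. They have the same leading term at $q=0$. For $Sq\le1$, (10) and (15) give
$$
H(U,V)\le Cq^\sigma(Sq)^{2\kappa}.
$$
For $Sq\ge1$, monotonicity in $q$ gives $V(t,q)\ge V(t,1/S)\ge cS^{-\sigma}$. Hence
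$$
H(U,V)\le Cq^\sigma\bigl(1+\ln(Sq)\bigr).
$$
Integrating against $q^{-\gamma-1}dq$, we find $X(t)\le CS^{\gamma-\sigma}$. So $X(t)\to0$ as $t\to0$.

But $X$ is non-negative, and it is non-increasing by Lemma 9. Therefore $X\equiv0$ and $U\equiv V$. ∎

### 2.3. Proof of Theorem 2

*Rescaling.* Let $f_t$ be as in the theorem. Put $T(s)=1/(s^\lambda b(1/s))$, and define $f^s_t$ by
$$
\int\varphi\,df^s_t=\frac1{b(1/s)}\int\varphi(x/s)\,f_{T(s)t}(dx).
$$
Its transforms are
$$
B^s(t,q)=\frac{B(T(s)t,q/s)}{b(1/s)},\qquad B^s_\lambda(t,q)=\frac{s^{-\lambda}B_\lambda(T(s)t,q/s)}{b(1/s)}.
$$
Thus $f^s$ is again a solution. Its initial transform $b_s(q)=b(q/s)/b(1/s)$ tends to $q^\sigma$ as $s\to\infty$.

Fix $\nu\in(\lambda_+,\sigma)$. Potter's bound [1, Theorem 1.5.6] gives $b_s(q)\le2q^\nu$ for $q\le1$ and all large $s$. Concavity gives $b_s(q)\le q$ for $q\ge1$. By (11) and Lemma 10, uniformly in large $s$,
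$$
B^s(t,q)\le2(q^\nu+q),\qquad M_\lambda[f^s_t]\le\frac Ct,\qquad
\int_{[R,\infty)}x^p\,df^s_t\le C(R^{p-\nu}+R^{p-1}) \tag{16}
$$
for $p=0$ and $p=\lambda$.

*Compactness.* The functions $B^s$ are concave in $q$ and satisfy $|\partial_tB^s|\le CB^s/t$. So every sequence $s_n\to\infty$ has a subsequence along which $B^{s_n}\to B^*$ locally uniformly on $(0,\infty)^2$.

Let $t_n\to t>0$ and $\mu_n=f^{s_n}_{t_n}$. By (16), these measures are vaguely relatively compact on $(0,\infty)$. Suppose that $\varphi$ is continuous and
$$
|\varphi(x)|\le C\min(x,1)(1+x^\lambda). \tag{17}
$$
For $r\le1\le R$, (16) gives
$$
\int_{(0,r)}|\varphi|\,d\mu_n\le C(r^{1-\lambda}+r),\qquad
\int_{[R,\infty)}|\varphi|\,d\mu_n\le CR^{\lambda_+-\nu}.
$$
Hence vague convergence of a subsequence implies convergence of the integrals of $\varphi$.

Taking $\varphi=e_q$, we see that every vague limit point has transform $B^*(t,\cdot)$. The limit point is therefore unique; call it $f^*_t$. We conclude that
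$$
\int\varphi\,df^{s_n}_{t_n}\longrightarrow\int\varphi\,df^*_t \tag{18}
$$
for every continuous $\varphi$ satisfying (17).

In particular, $B_\lambda^{s_n}\to B_\lambda[f^*_t]$ pointwise. By dominated convergence, $f^*$ satisfies (3) on $(0,\infty)$. Fatou's lemma gives $M_\lambda[f^*_t]\le C/t$. If $\lambda<0$, we also have $M_0[f_t^*]\le M_\lambda[f_t^*]+2B^*(t,1)$.

*Initial trace.* For $t\le1$, apply (14) and (16) with $R=t^{1/2}$. This gives
$$
B^s_\lambda(t,q)\le C\bigl(qt^{-1/2}+t^{(\lambda-1)/2}\bigr).
$$
Since $\lambda>-1$, the right side is integrable at $t=0$. By (11),
$$
0\le\ln\frac{b_s(q)}{B^s(t,q)}\le C\bigl(qt^{1/2}+t^{(1+\lambda)/2}\bigr).
$$
Letting $s=s_n\to\infty$ and then $t\to0$, we obtain $B^*(0+,q)=q^\sigma$.

So $f^*$ is the unique solution of Lemma 11. It depends neither on the subsequence nor on $f_0$. Such a solution does exist, because the construction applies to $f_0=\delta_1$ when $\sigma=1$, and to $f_0=x^{-1-\sigma}\mathbf 1_{x\ge1}\,dx$ when $\sigma<1$.

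*Identification of the limit.* For each $a>0$, the function $a^\sigma B^*(a^\theta t,q/a)$ is the transform of a solution with the same initial trace. By Lemma 11 it equals $B^*(t,q)$. Taking $a=t^{-1/\theta}$ shows that $f^*$ is self-similar. Its profile $F_\sigma=f_1^*$ satisfies (4) and is normalised by (15). Now (18), with $t_n\to1$, proves (5).

*Uniqueness of the profile.* Let $F$ be any normalised profile of order $\sigma$. Since $\Phi'\ge0$, equation (4) gives $\Phi_\lambda\le\sigma/\theta$. Letting $q\to\infty$, we get $M_\lambda[F]<\infty$. If $\lambda<0$, then also $M_0[F]\le M_\lambda[F]+2\Phi(1)<\infty$.

Hence $S^{-\sigma}\Phi(Sq)$, with $S=t^{1/\theta}$, is the transform of a solution on $(0,\infty)$. It tends to $q^\sigma$ as $t\to0$. Lemma 11 gives $F=F_\sigma$. ∎

### 2.4. Proof of Corollary 3

Divide (11) by $q$ and let $q\to0$. By dominated convergence, $M_1[f_t]=1$ for all $t$. Since $b(q)\sim q$, we may take $s=S$ in Theorem 2. The rescaled mass distributions thus converge vaguely to $xF_1$. They and their limit are probability measures, so the convergence holds against every bounded continuous function.

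Now let $\gamma>1$ be admissible and $\Phi=B[F_1]$. Apply Lemma 9 to the pair $f^*_{1+t}$, $f_t$. Here $\lambda<p<1$, so the moments $M_p$ are bounded by $M_\lambda+M_1$.

We check that $X(0)=\int_0^\infty H(\Phi,b)\,q^{-\gamma-1}dq$ is finite. For $q\le1$ we have
$$
0\le q-b(q)\le M_{3/2}[f_0]\,q^{3/2},\qquad 0\le q-\Phi(q)\le Cq^{1+\kappa},\qquad b(q)\ge b(1)q .
$$
By (10), $H(\Phi,b)\le C(q^2+q^{1+2\kappa})$ for $q\le1$. Also $2\kappa=2(1-\lambda)/(2-\lambda)\ge1-|\lambda|$, so $\gamma<\min(2,1+2\kappa)$. For $q\ge1$, we have $H(\Phi,b)\le Cq(1+\ln q)$, and $\gamma>1$. Hence $X(0)<\infty$.

By homogeneity of $H$,
$$
S^{\gamma-1}\int_0^\infty H\bigl(\Phi(q),\,S B[f_t](q/S)\bigr)\frac{dq}{q^{\gamma+1}}=X(t)\le X(0).
$$
Both arguments of $H$ are at most $q$. For $u,v\le q$, (10) gives $H(u,v)\ge(u-v)^2/(4q)$. This proves (6). ∎

## 3. Product kernels: the uniqueness

### 3.1. Two preparatory lemmas

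Put $\eta(y)=1-e^{-y}-ye^{-y}$. This function is positive, increasing and bounded on $(0,\infty)$, and $\eta(y)\sim y^2/2$ at zero. Define
$$
E_p[f](q)=\int\eta(qx)\,x^pf(dx)=B_p[f](q)-q\,B_p[f]'(q).
$$
After multiplying $F$ by $1-2\alpha$, we can write (7) as
$$
E_0[F]=B_\alpha[F]^2. \tag{19}
$$

**Lemma 12.** *If a non-negative measure $F$ of finite mass satisfies (19), then $M_p[F]<\infty$ for all $p\in[1,2)$.*

*Proof.* Suppose that $M_p[F]<\infty$ for some $p\in[1,1+\alpha]$. Since $e_q(x)\le(qx)^{p-\alpha}$, we have $B_\alpha[F](q)\le M_p[F]\,q^{p-\alpha}$. By (19),
$$
\eta(1)\,F([R,\infty))\le E_0[F](1/R)\le CR^{-2(p-\alpha)} .
$$
So $M_{p'}[F]<\infty$ for $1\le p'<2(p-\alpha)$.

Now $2(p-\alpha)\ge p+(1-2\alpha)$. Starting from $p=1$, we therefore reach $p=1+\alpha$ in finitely many steps. One more step completes the proof. ∎

**Lemma 13.** *Let $0<\alpha<1/2$ and $\rho=(3+\alpha)/2$. If $h$ is a signed measure with $\int x^\rho|h|(dx)<\infty$, then*
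$$
\int_0^\infty E_0[h]\,E_\alpha[h]\,\frac{dq}{q^4}\ge0,
$$
*and the integral converges absolutely.*

*Proof.* Since $\eta'(y)=ye^{-y}$, integration by parts gives
$$
\int_0^\infty q^{-z}\eta(qx)\,\frac{dq}q=\frac{\Gamma(2-z)}{z}\,x^z,\qquad 0<\operatorname{Re}z<2 .
$$
Both $\rho$ and $\rho-\alpha$ lie in $(0,2)$. As in Lemma 9, the functions $q^{-\rho}E_0[h]$ and $q^{\alpha-\rho}E_\alpha[h]$ belong to $L^1(dq/q)\cap L^2(dq/q)$.

Let $\mathcal M(z)=\int x^zh(dx)$ and $z=\rho+i\xi$, and take $\beta=\alpha$ in the definition of $n_2$. Since $2\rho-\alpha=3$, Plancherel's theorem yields
$$
\int_0^\infty E_0[h]E_\alpha[h]\,\frac{dq}{q^4}
=\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}n_2(z)\,\Bigl|\frac{\Gamma(2-z)}z\,\mathcal M(z)\Bigr|^2d\xi .
$$

For $j=2$ and this value of $\rho$, all intervals in (8) have length $\alpha$. The first is centred at $3/2$, and the others at $k+1/2$, $k\ge0$. Move the first interval so that its centre is $1$. This increases its $\omega_\xi$-measure, because the density of $\omega_\xi$ is decreasing.

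As $\alpha<1/2$, the intervals are now disjoint. Hence $|\arg n_2(z)|\le\pi/2$ on the line, and the lemma follows. ∎

### 3.2. Proof of Theorem 6

Existence is Proposition 1(b). Let $F$ and $\tilde F$ be two non-zero solutions of (19) with the same finite mass.

For $a>0$, let $F^a$ be $a^{-2\alpha}$ times the image of $\tilde F$ under $x\mapsto ax$. Then
$$
E_0[F^a](q)=a^{-2\alpha}E_0[\tilde F](aq),\qquad B_\alpha[F^a](q)=a^{-\alpha}B_\alpha[\tilde F](aq),
$$
so $F^a$ also solves (19). Moreover, $M_p[F^a]=a^{p-2\alpha}M_p[\tilde F]$. By Lemma 12, we can choose $a$ so that
$$
M_{1+\alpha}[F^a]=M_{1+\alpha}[F].
$$
With this choice, $B_\alpha[F]$ and $B_\alpha[F^a]$ have the same leading term at $q=0$.

Set $h=F-F^a$ and
$$
w(q)=\frac{B_\alpha[h](q)}{q},\qquad g(q)=\frac{B_\alpha[F](q)+B_\alpha[F^a](q)}{q}.
$$
By dominated convergence, $w(0+)=0$, $g(0+)<\infty$ and $g(+\infty)=0$. We also have $|w|\le g$ and
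$$
g'(q)=-q^{-2}\bigl(E_\alpha[F](q)+E_\alpha[F^a](q)\bigr)<0 .
$$

Subtracting the two equations (19) gives $E_0[h]=q^2gw$. By definition, $E_\alpha[h]=-q^2w'$. Lemma 12 allows us to apply Lemma 13, since $1<\rho<2$. The product $gw^2$ vanishes at both ends of $(0,\infty)$, so integration by parts gives
$$
0\le\int_0^\infty E_0[h]E_\alpha[h]\,\frac{dq}{q^4}=-\int_0^\infty g\,w\,w'\,dq=\frac12\int_0^\infty g'\,w^2\,dq .
$$
Since $g'<0$, it follows that $w\equiv0$. Thus $F=F^a$.

Equality of the masses now gives $a^{1-2\alpha}=1$. Hence $a=1$ and $F=\tilde F$. ∎
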